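\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\mdim}{{\rm mdim}}
\newcommand{\Ddim}{{\rm Ddim}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\dv}{{\rm div}}
\newcommand{\rM}{{\rm M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Nb}{{\mathbb N}}

\allowdisplaybreaks

\begin{document}

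\title{Lindenstrauss's Theorems Fail for Sofic Mean Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every non-abelian free group of finite rank and every closed orientable hyperbolic surface group, we construct a free minimal action whose sofic mean topological dimension is at most zero for all sofic approximation sequences, while for a suitable sequence its sofic metric mean dimension is infinite in every compatible metric. The action embeds into no cubical shift and does not have the small-boundary property. We also show that, for all sofic groups, sofic metric mean dimension is bounded by Meyerovitch's dynamical dimension. These results answer two questions of Li.
\end{abstract}

\maketitle

\section{Introduction} \label{S-introduction}

The mean dimension of Gromov \cite{Gromov} and Lindenstrauss and Weiss \cite{LW} owes much of its importance to three theorems of Lindenstrauss \cite{Lin}. For a $\Zb$-action on a compact metrizable space $X$ with an infinite minimal factor, they say the following.
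\begin{enumerate}
\item[(L1)] Some compatible metric on $X$ has metric mean dimension equal to the mean dimension of $X$.
\item[(L2)] If the mean dimension is finite, then $X$ embeds equivariantly into the shift over a finite-dimensional cube.
\item[(L3)] If the mean dimension is zero, then $X$ has the small-boundary property.
\end{enumerate}
These results were later extended to $\Zb^k$-actions with the marker property \cite{GLT}; see \cite{GL, Mey} for other amenable groups. Freeness alone is not enough, since Dranishnikov and Levin found a free $\Zb$-action violating (L2) \cite{DL}. Their example led Meyerovitch \cite{Mey} to a new invariant, the dynamical dimension, which agrees with mean dimension for actions of amenable groups with the uniform Rokhlin property. It has since been studied in \cite{GPW, Shi}.

Li \cite{Li} defined the mean topological dimension $\mdim_\Sigma$ and the metric mean dimension $\mdim_{\Sigma,\rM}$ for actions of a sofic group with a sofic approximation sequence $\Sigma$. He proved that the first is bounded by the second, that both are finite for subsystems of cubical shifts, and that the small-boundary property forces $\mdim_\Sigma\le 0$. He asked whether (L1) holds in this setting \cite[Question 6.6]{Li}, and raised the problem of how far (L3) extends \cite[Section 8]{Li}. The two invariants have been computed for algebraic actions \cite{Hayes, LL}, and X. Li and Z. Liu recently showed that $\mdim_\Sigma$ can depend on $\Sigma$ \cite{LiLiu}.

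Our main result is that all three theorems fail for free groups, even for actions which are free and minimal.

\begin{theorem} \label{T-main}
Let $G$ be a non-abelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least $2$. There is a minimal action of $G$ on a compact metrizable space $X$, having a free profinite action as a factor, with the following properties.
\begin{enumerate}
\item $\mdim_\Sigma(X)\le 0$ for every sofic approximation sequence $\Sigma$ of $G$.
\item There is a sofic approximation sequence $\Sigma_0$ of $G$ such that $\mdim_{\Sigma_0}(X)=0$ and $\mdim_{\Sigma_0,\rM}(X,\rho')=+\infty$ for every compatible metric $\rho'$ on $X$.
\item $X$ does not embed equivariantly into $([0,1]^m)^G$ for any $m\in\Nb$.
\item $X$ has infinite dynamical dimension and does not have the small-boundary property.
\end{enumerate}
\end{theorem}

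Since (1) holds for every $\Sigma$, the statements (L2) and (L3) cannot be rescued by a good choice of $\Sigma$, or by taking the supremum over all $\Sigma$. The sequence $\Sigma_0$ consists of genuine transitive actions whose Schreier graphs form an expander family. It is built for the purpose, and we do not know whether (L1) can fail along, say, a chain of normal subgroups. In the positive direction, Theorem~\ref{T-Ddim} bounds $\mdim_{\Sigma,\rM}$ by the dynamical dimension for all sofic groups, which answers \cite[Question 8.6]{Li}.

Here is the idea. The points of a cube $[0,1]^d$ whose coordinates have a given empirical distribution form a set of width $o(d)$, because one can cut $[0,1]$ at points which this distribution does not charge. Yet these sets fill the cube, and at any fixed precision there are only boundedly many of them, so one of them has nearly full metric entropy. This is related to Gromov's maps with fibers of small width \cite{Gromov88}, which Tsukamoto brought into mean dimension theory \cite{Tsukamoto}. On an expander, an empirical distribution can be enforced by local rules involving bounded flows. We add further rules tying the distribution to the finite quotients of the underlying graph. On a single graph, either the distribution is then essentially pinned down, or the graph splits into many pieces which all carry the same distribution. In both cases the width is small. A metric, however, must serve all graphs at once. We deform the graph by fractional Dehn twists and find the whole cube in the resulting family.

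The deformation is described in Section~\ref{S-twist} and the local rules in Section~\ref{S-subshift}. Section~\ref{S-top} contains the estimate for widths. We build $X$ and prove (1) in Section~\ref{S-minimal}, and prove (2) and (3) in Section~\ref{S-metric}. Section~\ref{S-Ddim} treats dynamical dimension and proves (4).

We use the notation of \cite{Li}. Write $[d]=\{1,\dots,d\}$. For a finite open cover $\cU$ of a compact space, $\cD(\cU)$ is the least order of a finite open refinement. Let a countable group $G$ act on a compact metric space $(X,\rho)$. On $X^{[d]}$, let $\rho_2$ and $\rho_\infty$ be the quadratic mean and the maximum of the coordinate distances. For $\sigma:G\to\Sym(d)$, a nonempty finite $F\subseteq G$ and $\delta>0$, the compact set $\Map(\rho,F,\delta,\sigma)$ consists of the $\varphi\in X^{[d]}$ with $\rho_2(\varphi\circ\sigma_g,g\varphi)\le\delta$ for all $g\in F$. For $\Sigma=\{\sigma_i:G\to\Sym(d_i)\}$ put
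\begin{align*}
\cD_\Sigma(\cU)&=\inf_{F,\delta}\varlimsup_{i\to\infty}\frac1{d_i}\cD\big(\cU^{d_i}|_{\Map(\rho,F,\delta,\sigma_i)}\big),\\
h^\varepsilon_{\Sigma,\infty}(\rho)&=\inf_{F,\delta}\varlimsup_{i\to\infty}\frac1{d_i}\log N_\varepsilon\big(\Map(\rho,F,\delta,\sigma_i),\rho_\infty\big),
\end{align*}
where $N_\varepsilon$ is the largest size of an $\varepsilon$-separated subset, and empty sets contribute $-\infty$. Then
$$\mdim_\Sigma(X)=\sup_\cU\cD_\Sigma(\cU),\qquad \mdim_{\Sigma,\rM}(X,\rho)=\varliminf_{\varepsilon\to0}\frac{h^\varepsilon_{\Sigma,\infty}(\rho)}{|\log\varepsilon|},$$
and $\mdim_{\Sigma,\rM}(X)$ is the infimum of the latter over compatible metrics. For two compatible metrics, the two families of $\Map$ spaces are cofinal under inclusion, uniformly in $\sigma$ \cite[proof of Lemma 2.9]{Li}. We shall twice use the following variant of \cite[Lemma 8.5]{Li}.

\begin{lemma} \label{L-empirical}
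Let $f:X\to\Rb$ be bounded and upper semicontinuous, with $\int f\,d\mu<\beta$ for every invariant Borel probability measure $\mu$. Then there are $F$ and $\delta$ such that $\frac1d\sum_{v\in[d]}f(\varphi(v))<\beta$ for all $\sigma:G\to\Sym(d)$ and $\varphi\in\Map(\rho,F,\delta,\sigma)$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $F\nearrow G$ and $\delta\to0$. Any weak$^*$ limit point $\mu$ of their empirical measures is invariant, and $\int f\,d\mu\ge\beta$ by upper semicontinuity.
\end{proof}

\section{Twisted Congruence Actions} \label{S-twist}

In this section we construct $\Sigma_0$. Until the end of Section~\ref{S-metric} we assume only the following about $G$: it is a subgroup of $\SL_2(\Qb)$, and it is an HNN extension
$$G=\langle\Gamma,b\mid bab^{-1}=a'\rangle,$$
where $\Gamma$ is finitely generated and contains a non-abelian free group, and $a,a'\in\Gamma$ have infinite order.

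The groups in Theorem~\ref{T-main} qualify. The free group on $a,b,c_1,\dots,c_r$, where $r\ge0$, embeds into $\SL_2(\Zb)$, and we take $\Gamma=\langle a,bab^{-1},c_1,\dots,c_r\rangle$. A closed orientable surface group of genus at least $2$ embeds into $\SL_2(\Qb)$ \cite{Takeuchi}, and we cut the surface along a non-separating simple closed curve.

Fix a finite symmetric generating set $S$ of $\Gamma$, and let $|g|$ be the word length on $G$ for $S\cup\{b^{\pm1}\}$. Let $\alpha$ be the Dehn twist, that is, the automorphism of $G$ which fixes $\Gamma$ pointwise and sends $b$ to $ba$.

The group $\Gamma$ is not virtually solvable, so it is Zariski dense in $\SL_2$. Strong approximation \cite{Weisfeiler} and the theorem of Salehi Golsefidy and Varj\'u \cite{SV}, due to Bourgain, Gamburd and Sarnak \cite{BGS} for subgroups of $\SL_2(\Zb)$, therefore give the following.

\begin{theorem} \label{T-expander}
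There are $q_0\in\Nb$ and $c_0>0$ such that, for every square-free $q$ coprime to $q_0$, reduction modulo $q$ maps $\Gamma$ onto $V=\SL_2(\Zb/q\Zb)$, and
$$\sum_{\gamma\in S}|\gamma A\triangle A|\ge c_0\min(|A|,|V\setminus A|)\quad\mbox{for all }A\subseteq V.$$
\end{theorem}

Replacing $q_0$ by a multiple, we assume that $6\mid q_0$, that $G\subseteq\SL_2(\Zb[1/q_0])$, and that $a$ is non-central modulo every prime $p\nmid q_0$. The conjugacy class of $a$ in $\SL_2(\Zb/p\Zb)$ then has at least $(p^2-1)/2\ge p$ elements.

Choose pairwise distinct primes $r_k$ for $k\in\Nb$ and $p_{n,j}$ for $1\le j\le n$, none dividing $q_0$, with $p_{n,j}\ge n^5$. Set
$$Y=\prod_{i\ge1}\SL_2(\Zb/r_i\Zb),\quad Y_k=\prod_{i\le k}\SL_2(\Zb/r_i\Zb),\quad Q_{n,j}=\SL_2(\Zb/p_{n,j}\Zb),$$
and write $y|_k$ for the image of $y\in Y$ in $Y_k$. The group $G$ acts on all of these by left multiplication, and its action on $Y$ is free and minimal. Put
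$$P_k=\{(n,j):1\le j\le n\le k\},\qquad V_k=Y_k\times\prod_{p\in P_k}Q_p.$$
By the Chinese remainder theorem, Theorem~\ref{T-expander} applies to $V_k$.

Let $M_k$ be the number of $\langle a\rangle$-orbits in $Y_k$. These orbits have equal size. Also $M_k\ge5^k$, as $\langle a\rangle$ lies in the centralizer of $a$. Let $\nu:Y_k\to\{1/M_k,2/M_k,\dots,1\}$ be a function whose fibers are these orbits. For $s\in[0,1]^{P_k}$ define a permutation $T_s$ of $V_k$ by
$$T_s\big(y,(q_p)_p\big)=\big(y,(q'_p)_p\big),\qquad q'_p=\begin{cases}aq_p&\mbox{if }\nu(y)\le s_p,\\ q_p&\mbox{otherwise.}\end{cases}$$
It commutes with left multiplication by $a$. Hence
$$\sigma^s_\gamma(v)=\gamma v\quad(\gamma\in\Gamma),\qquad\sigma^s_b(v)=b\,T_s(v)$$
defines an action $\sigma^s$ of $G$ on $V_k$. It projects onto left multiplication on $Y_k$. Writing $q_p(v)$ for the $Q_p$-coordinate of $v$, we have
\begin{equation} \label{E-ends}
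q_p(\sigma^s_g(v))=\alpha^\iota(g)\,q_p(v)\quad\mbox{for all }g\in G,\mbox{ if }s_p=\iota\in\{0,1\}.
\end{equation}

Let $\cS_k$ be the set of all the actions $\sigma^s$. It has at most $(M_k+1)^{k^2}$ elements, so
\begin{equation} \label{E-few}
\log|\cS_k|=o(|V_k|).
\end{equation}
We let $\Sigma_0$ list the members of $\cS_1$, then those of $\cS_2$, and so on. A nontrivial element of $G$ has no fixed point in $Y_k$ for large $k$, so $\Sigma_0$ is a sofic approximation sequence.

The next lemma says that $\sigma^s$ varies almost continuously with $s$.

\begin{lemma} \label{L-continuous}
For each $k$ there is a continuous partition of unity $(w_\sigma)_{\sigma\in\cS_k}$ on $[0,1]^{P_k}$ with the following property. For every finite $F\subseteq G$, the proportion of $v\in V_k$ such that
$$\sigma_g(v)=\sigma^s_g(v)\quad\mbox{for all }g\in F\mbox{ and all }\sigma\mbox{ with }w_\sigma(s)>0$$
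tends to $1$ as $k\to\infty$, uniformly in $s$.
\end{lemma}
\begin{proof}
Take $w_\sigma$ supported in the open $1/M_k$-neighborhood of $\{s':\sigma^{s'}=\sigma\}$ for the maximum norm. Fix $s$, and let $E$ be the set of $y\in Y_k$ with $|\nu(y)-s_p|<1/M_k$ for some $p$. Its density is at most $2k^2/M_k$. If $\|s'-s\|_\infty<1/M_k$, then $T_{s'}$ and $T_s$ agree over $Y_k\setminus E$. Write each $g\in F$ as a word in $S\cup\{b^{\pm1}\}$. All our actions agree on $Y_k$, so the required equalities hold unless the $Y_k$-coordinate of $v$ lies in one of a bounded number of translates of $E$, the bound depending only on $F$.
\end{proof}

Expansion is used only through the following lemma.

\begin{lemma} \label{L-flow}
There is $C>0$ with the following property. For every $k$ there are continuous maps $U_\gamma$, $\gamma\in S$, from the set of functions $h:V_k\to[-1,1]$ with sum zero to $[0,1]^{V_k}$, such that
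$$h(v)=C\sum_{\gamma\in S}\big(U_\gamma h(\gamma v)-U_\gamma h(v)\big)\quad\mbox{for all }v\in V_k.$$
\end{lemma}
\begin{proof}
For $u\in\Rb^{S\times V_k}$ put $\dv\,u(v)=\sum_\gamma(u_\gamma(\gamma v)-u_\gamma(v))$. The adjoint is $(\dv^*f)_\gamma(v)=f(\gamma^{-1}v)-f(v)$. Applying Theorem~\ref{T-expander} to the sets $\{f>t\}$ and integrating over $t$, we get $\|\dv^*f\|_1\ge c_0\|f-m\|_1$, where $m$ is a median of $f$. Thus
$$|\langle h,f\rangle|=|\langle h,f-m\rangle|\le c_0^{-1}\|\dv^*f\|_1.$$
By the Hahn-Banach theorem, $h=\dv\,u$ for some $u$ with $\|u\|_\infty\le c_0^{-1}$. Let $R$ be a linear right inverse of $\dv$ on the functions with sum zero. For $h'$ near $h$, the solution $u+R(h'-h)$ of $\dv\,u'=h'$ has norm at most $1+c_0^{-1}$. A partition of unity combines these local solutions into a continuous solution $u(h)$ with the same bound. Take $C=2+2c_0^{-1}$ and $U_\gamma h=\frac12+u(h)_\gamma/C$.
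\end{proof}

\section{A Subshift Recording Its Own Statistics} \label{S-subshift}

In this section we define a subshift $Z$ over the Hilbert cube and construct finite models for it.

Let $I_0=\Zb$. For $n\ge1$ let $I_n$ be a finite set of indices, consisting of the following symbols for $j\in[n]$ and $\iota\in\{0,1\}$:
$$t_{n,j},\qquad u_{n,j,\iota,\gamma}\ \ (\gamma\in S),\qquad c_{n,j,\iota,q}\ \ (q\in Q_{n,j}).$$
Put $I=\bigsqcup_{n\ge0}I_n$ and $K=[0,1]^I$. Let $G$ act on $K^G$ by $(gx)(h)=x(hg)$. For $i\in I$ set $\pi_i(x)=x(e_G)_i$. When $i$ is one of the symbols above we write just $i$ for $\pi_i$; for example $t_{n,j}(x)=x(e_G)_{t_{n,j}}$.

Choose pairs $(i_n,J_n)$, $n\ge1$, where $i_n\in I_0\cup\dots\cup I_{n-1}$ and $J_n\subseteq[0,1]$ is a nonempty open interval with rational endpoints, so that every pair consisting of an element of $I$ and such an interval occurs infinitely often. Choose distinct points $\tau_{n,1},\dots,\tau_{n,n}\in J_n$, and continuous functions $\chi_{n,1},\dots,\chi_{n,n}:[0,1]\to[0,1]$ with disjoint supports and $\chi_{n,j}(\tau_{n,j})=1$. For $t\in[0,1]$ put
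$$\lambda_{n,0}(t)=\max(0,1-nt/2),\qquad\lambda_{n,1}(t)=\max(0,t-3/n).$$

\begin{definition} \label{D-Z}
Let $Z$ be the set of points of $K^G$ all of whose translates $x$ satisfy the following, for all $n\ge1$, $j\in[n]$ and $\iota\in\{0,1\}$.
\begin{enumerate}
\item[(Z1)] $t_{n,j}(gx)=t_{n,j}(x)$ for all $g\in G$.
\item[(Z2)] $\chi_{n,j}(\pi_{i_n}(b^{-\iota}x))=t_{n,j}(x)+C\sum_{\gamma\in S}\big(u_{n,j,\iota,\gamma}(\gamma x)-u_{n,j,\iota,\gamma}(x)\big)$.
\item[(Z3)] At most one of the numbers $c_{n,j,\iota,q}(x)$, $q\in Q_{n,j}$, is nonzero, their sum is $\lambda_{n,\iota}(t_{n,j}(x))$, and $c_{n,j,\iota,\alpha^\iota(g)q}(gx)=c_{n,j,\iota,q}(x)$ for all $g$ and $q$.
\end{enumerate}
Let $Z^\circ$ be the set of $x\in Z$ with $x(g)_{-1}=x(g)_{-2}=0$ for all $g\in G$.
\end{definition}

Both sets are closed and invariant. Condition (Z2) makes $t_{n,j}$ the average of $\chi_{n,j}\circ\pi_{i_n}$. Condition (Z3) demands an equivariant labelling by $Q_{n,j}$ when this average is below $2/n$, and an $\alpha$-twisted one when it is above $3/n$. The coordinates $-1$ and $-2$ are reserved for Section~\ref{S-minimal}.

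For $\xi\in K^{V_k}$, $\sigma\in\cS_k$ and $v\in V_k$, define $\xi^{\sigma,v}\in K^G$ by $\xi^{\sigma,v}(g)=\xi(\sigma_g(v))$. Then $g\xi^{\sigma,v}=\xi^{\sigma,\sigma_g(v)}$.

\begin{lemma} \label{L-models}
Let $m\in\Nb$. For each $k$ there is a continuous map
$$[0,1]^{V_k\times[m]}\times[0,1]^{P_k}\to K^{V_k}\times[0,1]^{P_k},\qquad(z,s)\mapsto(\xi_{z,s},\Psi(z,s)),$$
with $\xi_{z,s}(v)_i=z(v,i)$ for $i\in[m]$, such that the following holds. For every open set $O\supseteq Z^\circ$, the proportion of $v\in V_k$ with $(\xi_{z,s})^{\sigma^s,v}\in O$ tends to $1$ as $k\to\infty$, uniformly over the pairs $(z,s)$ with $\Psi(z,s)=s$. In particular, $Z^\circ\ne\emptyset$.
\end{lemma}
\begin{proof}
We define $\xi=\xi_{z,s}$. The coordinates in $[m]$ are given by $z$. The other coordinates in $I_0$, and those in $I_n$ for $n>k$, are $0$. For $n=1,\dots,k$ in turn, and $j\in[n]$, put
$$\bar t_{n,j}=\frac1{|V_k|}\sum_{v}\chi_{n,j}(\xi(v)_{i_n}),\qquad h_\iota(v)=\sum_{\sigma\in\cS_k}w_\sigma(s)\chi_{n,j}\big(\xi(\sigma_{b^{-\iota}}(v))_{i_n}\big)-\bar t_{n,j}.$$
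The function $h_\iota$ has sum zero and values in $[-1,1]$. Let the coordinate $t_{n,j}$ of $\xi(v)$ be $\bar t_{n,j}$, and let the coordinate $u_{n,j,\iota,\gamma}$ be $U_\gamma h_\iota(v)$. Let the coordinate $c_{n,j,\iota,q}$ be $\lambda_{n,\iota}(\bar t_{n,j})$ if $q=q_{n,j}(v)$, and $0$ otherwise. Finally set
$$\Psi(z,s)_{n,j}=\min\big(1,\max(0,n\bar t_{n,j}-2)\big).$$
All of these depend continuously on $(z,s)$.

Suppose that $\Psi(z,s)=s$, and let $x=\xi^{\sigma^s,v}$ and $n\le k$. Then $x$ satisfies (Z1). If $\lambda_{n,\iota}(\bar t_{n,j})>0$, then $s_{n,j}=\iota$, so $x$ satisfies (Z3) by \eqref{E-ends}. By Lemma~\ref{L-flow}, $x$ satisfies (Z2) provided that $\sigma_{b^{-1}}(v)=\sigma^s_{b^{-1}}(v)$ whenever $w_\sigma(s)>0$. By Lemma~\ref{L-continuous} this excludes $o(|V_k|)$ points $v$.

Consider the closed set of $x\in K^G$ such that, for $|g|\le N$, the point $gx$ satisfies $\pi_{-1}=\pi_{-2}=0$ and (Z1)--(Z3) for all $n\le N$. These sets decrease to $Z^\circ$ as $N\to\infty$, so one of them lies in $O$. This proves the assertion about proportions. Brouwer's theorem provides pairs with $\Psi(z,s)=s$, so $O$ cannot be empty. Hence $Z^\circ\neq\emptyset$.
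\end{proof}

Fix positive numbers $m_{g,i}$ with sum $1$, and give $K^G$ the metric
$$\rho(x,x')=\sum_{g\in G,\,i\in I}m_{g,i}|x(g)_i-x'(g)_i|,$$
which has diameter $1$. Put $D(x)=\rho(x,Z)$. Let $W=Y\times K^G$ with the product action. We also write $\rho$ for the maximum of this metric and a compatible metric on $Y$, and we regard functions on $K^G$ as functions on $W$.

\section{Sofic Mean Topological Dimension near the Subshift} \label{S-top}

In this section we show that systems which are statistically close to $Y\times Z$ have small width, uniformly in the sofic approximation sequence.

\begin{proposition} \label{P-width}
For every finite open cover $\cU$ of $W$ and every $\beta>0$ there is $\delta>0$ with the following property. If $W'\subseteq W$ is closed and invariant, and $\int D\,d\mu\le\delta$ for every invariant Borel probability measure $\mu$ on $W'$, then $\cD_\Sigma(\cU|_{W'})\le\beta$ for every sofic approximation sequence $\Sigma$.
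\end{proposition}

We first describe some ways of cutting $K^G$ along one coordinate. Fix $n$, and drop it from the subscripts of $i_n$, $t_{n,j}$, $\tau_{n,j}$, $\chi_{n,j}$ and $Q_{n,j}$. Choose a finite set $\Theta\subseteq(1/n,2/n)$ and injections $\theta_j:Q_j\to\Theta$ for $j\in[n]$. For $j\in[n]$ let
$$B_j=\{x:\pi_i(x)=\tau_j\}.$$
For $\theta\in\Theta$ let $O_\theta$ be the open set of $x$ such that no $t_j(x)$ equals $\theta$ and some $t_j(x)$ is less than $\theta$. The least index $l(x)$ with $t_{l(x)}(x)<\theta$ is locally constant on $O_\theta$. Let
$$B^\theta=K^G\setminus\{x\in O_\theta:\pi_i(x)\ne\tau_{l(x)}\}.$$
Denote by $\sB_n$ the finite family of all the sets $B_j$ and $B^\theta$. Each $B\in\sB_n$ is closed, and there are open sets $O^\pm$ with
\begin{equation} \label{E-sides}
K^G\setminus B=O^-\sqcup O^+,\quad O^-\subseteq\{\pi_{i_n}<\sup J_n\},\quad O^+\subseteq\{\pi_{i_n}>\inf J_n\}.
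\end{equation}

In the next lemma it is essential that the function $B$ is chosen before the map $\xi$. Probability spaces need not be standard, and we ignore null sets.

\begin{lemma} \label{L-dichotomy}
Let $G$ act on a probability space $(\Omega,\mu)$ preserving the measure, and let $n\in\Nb$. There is a measurable function $B:\Omega\to\sB_n$ such that every equivariant measurable map $\xi:\Omega\to Z$ satisfies
$$\mu\{\omega:\xi(\omega)\in B(\omega)\}\le10/n.$$
\end{lemma}
\begin{proof}
Let $\cI$ be the $\sigma$-algebra of $G$-invariant sets. For $j\in[n]$ and $\iota\in\{0,1\}$, consider the sets $E\in\cI$ admitting a measurable map $\psi:E\to Q_j$ with $\psi(g\omega)=\alpha^\iota(g)\psi(\omega)$ for all $g\in G$. This class is closed under countable unions, so it has a largest member $E_j^\iota$. Fix a corresponding map $\psi_j^\iota$.

We record three properties of an arbitrary equivariant $\xi:\Omega\to Z$. Write $t_j$ also for the $\cI$-measurable function $t_j\circ\xi$. By (Z3),
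\begin{equation} \label{E-cert}
\{t_j<2/n\}\subseteq E_j^0,\qquad\{t_j>3/n\}\subseteq E_j^1.
\end{equation}
Integrating (Z2) over a $\Gamma$-invariant set $A$ gives $\int_{b^{-\iota}A}\chi_j\circ\pi_i\circ\xi\,d\mu=\int_At_j\,d\mu$. Hence
\begin{equation} \label{E-average}
\mu\big(b^{-\iota}A\cap\{\pi_i\circ\xi=\tau_j\}\big)\le\int_At_j\,d\mu\qquad(\iota=0,1).
\end{equation}
Taking $A\in\cI$ in the same identity and using $\sum_j\chi_j\le1$, we get $\sum_jt_j\le1$. Thus
\begin{equation} \label{E-min}
\min_jt_j\le1/n.
\end{equation}

We may assume that some $\xi$ exists. By \eqref{E-cert} and \eqref{E-min} the sets $E_j^0$ then cover $\Omega$. Partition $\Omega$ into invariant sets $\Omega_j\subseteq E_j^0$, and put $\Omega_j'=\Omega_j\cap E_j^1$. On $\Omega_j\setminus\Omega_j'$ we set $B(\omega)=B_j$. For every $\xi$ we have $t_j\le3/n$ there. So by \eqref{E-average} these sets together contribute at most $3/n$ to the measure in question.

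On $\Omega_j'$ define $\kappa=(\psi_j^0)^{-1}\psi_j^1$. This function is $\Gamma$-invariant, and
\begin{equation} \label{E-conj}
\kappa(b\omega)\kappa(\omega)^{-1}=\psi_j^0(\omega)^{-1}a\,\psi_j^0(\omega).
\end{equation}
Since $G$ acts transitively on $Q_j$, the conditional distribution of $\psi_j^0$ given $\cI$ is uniform. So the conditional distribution of \eqref{E-conj} is uniform on a conjugacy class with at least $n^5$ elements. Call $q\in Q_j$ \emph{heavy at} $\omega$ if $\mu(\kappa=q\mid\cI)(\omega)>n^{-2}$. The set of heavy elements is a $G$-invariant function of $\omega$ and has at most $n^2$ members. Let $\Lambda_j$ be the $\Gamma$-invariant set of $\omega\in\Omega_j'$ at which $\kappa(\omega)$ is not heavy. If neither $\omega$ nor $b\omega$ is in $\Lambda_j$, then \eqref{E-conj} lies in a set of at most $n^4$ elements, which depends $\cI$-measurably on $\omega$. Therefore
$$\mu\big(\Omega_j'\setminus(\Lambda_j\cup b^{-1}\Lambda_j)\big)\le\mu(\Omega_j')/n.$$
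On these sets we define $B$ arbitrarily. They contribute at most $1/n$.

Put $\Lambda=\bigcup_j\Lambda_j$, and let $\vartheta:\Lambda\to\Theta$ be the $\Gamma$-invariant function equal to $\theta_j\circ\kappa$ on $\Lambda_j$. Set
$$B(\omega)=B^{\vartheta(\omega)}\ \mbox{ on }\Lambda,\qquad B(\omega)=B^{\vartheta(b\omega)}\ \mbox{ on }b^{-1}\Lambda\setminus\Lambda.$$
It remains to show that, for every $\xi$ and $\iota\in\{0,1\}$,
\begin{equation} \label{E-light}
\mu\{\omega\in b^{-\iota}\Lambda:\xi(\omega)\in B^{\vartheta(b^\iota\omega)}\}\le3/n.
\end{equation}
Each $t_l$ is $\cI$-measurable and each $\theta_j$ is injective. Conditioning on $\cI$, we get $\mu\{\omega\in\Lambda:\vartheta(\omega)=t_l(\omega)\}\le n^{-2}$. So the set of $\omega\in b^{-\iota}\Lambda$ with $\vartheta(b^\iota\omega)=t_l(\omega)$ for some $l\in[n]$ has measure at most $1/n$. At the other points of $b^{-\iota}\Lambda$ we have $\xi(\omega)\in O_{\vartheta(b^\iota\omega)}$, by \eqref{E-min}. Let $A_l$ be the set of points of $\Lambda$ at which $l$ is the least index with $t_l<\vartheta$. These sets are disjoint and $\Gamma$-invariant, and $t_l<2/n$ on $A_l$. By \eqref{E-average},
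$$\sum_l\mu\big(b^{-\iota}A_l\cap\{\pi_i\circ\xi=\tau_l\}\big)\le\sum_l\int_{A_l}t_l\,d\mu\le2/n.$$
This proves \eqref{E-light}.
\end{proof}

Given a finite open cover $\cU$ of $W$, call a closed set $B\subseteq W$ a \emph{$\cU$-cut} if its complement is a finite disjoint union of open sets, each contained in a member of $\cU$.

\begin{lemma} \label{L-cuts}
For every $\cU$ and $\beta>0$ there is a finite family $\sB$ of $\cU$-cuts with the following property. For every measure-preserving action of $G$ on a probability space $(\Omega,\mu)$ there is a measurable $B:\Omega\to\sB$ such that $\mu\{\omega:\xi(\omega)\in B(\omega)\}<\beta$ for every equivariant measurable $\xi:\Omega\to Y\times Z$.
\end{lemma}
\begin{proof}
Choose $k,T\in\Nb$ and finite sets $F\subseteq G$, $I'\subseteq I$ so that a subset of $W$ lies in a member of $\cU$ as soon as $y|_k$ is constant on it and each $x(g)_i$, for $g\in F$ and $i\in I'$, varies on it by at most $2/T$. For each $i\in I'$ and $l\in[T]$ choose $n$ with $i_n=i$ and $J_n=(\frac{l-1}T,\frac lT)$. We can arrange that the set $H$ of chosen integers satisfies $|F|\sum_{n\in H}10/n<\beta$. Let $\sB$ consist of the sets
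$$Y\times\bigcup_{g\in F,\,n\in H}g^{-1}B_{g,n},\qquad B_{g,n}\in\sB_n.$$
They are $\cU$-cuts by \eqref{E-sides}. At $\omega$, take for $B_{g,n}$ the value at $g\omega$ of the function which Lemma~\ref{L-dichotomy} gives for $n$.
\end{proof}

\begin{lemma} \label{L-order}
Let $B_1,\dots,B_d$ be $\cU$-cuts, and let $M\subseteq W^{[d]}$ be compact. If every $\varphi\in M$ satisfies $\varphi(v)\in B_v$ for at most $r$ indices $v$, then $\cD(\cU^d|_M)\le r|\cU|$.
\end{lemma}
\begin{proof}
By compactness, the hypothesis still holds when each $B_v$ is replaced by a small open neighborhood $N_v$. Write $W\setminus N_v$ as a disjoint union of compact sets $C_U\subseteq U$, for $U\in\cU$. The open sets $U\setminus\bigcup_{U'\ne U}C_{U'}$ cover $W$. A partition of unity subordinate to them is a map $p_v$ from $W$ to the simplex spanned by $\cU$, which sends $W\setminus N_v$ to vertices. The map $\varphi\mapsto(p_v(\varphi(v)))_v$ sends $M$ into a polyhedron of dimension at most $r|\cU|$, and each of its fibers lies in a member of $\cU^d$. The existence of such a map gives the bound \cite[Proposition 2.4]{LW}.
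\end{proof}

We can now pass from measure-preserving actions to finite models.

\begin{proof}[Proof of Proposition~\ref{P-width}]
Take $\sB$ from Lemma~\ref{L-cuts} for $\cU$ and $\beta'=\beta/|\cU|$. We claim that there are a finite $F\subseteq G$ and $\delta>0$ with the following property. Let $\sigma:G\to\Sym(d)$ be such that, for all $g,h\in F$, the permutations $\sigma_g\sigma_h$ and $\sigma_{gh}$ differ at no more than $\delta d$ points. Then there are $B_1,\dots,B_d\in\sB$ such that every $W$-valued $\varphi\in\Map(\rho,F,\delta,\sigma)$ with $\frac1d\sum_vD(\varphi(v))\le2\delta$ satisfies $\varphi(v)\in B_v$ for at most $\beta'd$ indices $v$.

Suppose not, and take counterexamples $\sigma_k:G\to\Sym(d_k)$ for $F_k\nearrow G$ and $\delta_k\to0$. Let $(\Omega,\mu)$ be the ultraproduct of the sets $[d_k]$ along a free ultrafilter, with its Loeb measure (see \cite{ES}). The $\sigma_k$ induce a measure-preserving action of $G$ on a conull subset of $\Omega$. Let $B:\Omega\to\sB$ be given by Lemma~\ref{L-cuts}. Every measurable set agrees almost everywhere with an ultraproduct of subsets of the $[d_k]$. So we may assume that $B$ is the ultraproduct of functions $B^{(k)}:[d_k]\to\sB$. As $\sigma_k$ is a counterexample, there is $\varphi_k\in\Map(\rho,F_k,\delta_k,\sigma_k)$ with
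$$\frac1{d_k}\sum_vD(\varphi_k(v))\le2\delta_k\quad\mbox{and}\quad|\{v:\varphi_k(v)\in B^{(k)}(v)\}|>\beta'd_k.$$
The ultralimit $\xi:\Omega\to W$ of the $\varphi_k$ is measurable. Almost everywhere it is equivariant and takes values in $Y\times Z$. Since $\sB$ is a finite family of closed sets, $\mu\{\omega:\xi(\omega)\in B(\omega)\}\ge\beta'$. This contradiction proves the claim.

Now let $W'$ and $\Sigma$ be as in the statement, with this $\delta$. By Lemma~\ref{L-empirical} there are $F'\supseteq F$ and $\delta'\le\delta$ such that the average of $D$ is at most $2\delta$ along every member of $\Map(\rho|_{W'},F',\delta',\sigma)$. The claim applies to all but finitely many terms of $\Sigma$, and Lemma~\ref{L-order} gives $\cD_\Sigma(\cU|_{W'})\le\beta'|\cU|=\beta$.
\end{proof}

\section{A Minimal Action} \label{S-minimal}

In this section we construct $X$ and prove Theorem~\ref{T-main}(1). As in \cite{LW}, we obtain minimality by writing all patterns on sparse subsets of each orbit. To make room for them we allow the rules of $Z$ to be broken, and we control the density of the errors by a bounded flow.

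Let $g_1,g_2$ freely generate a free subgroup of $G$. For $x\in K^G$ and $\delta>0$ put
$$\partial(x)=\sum_{l=1}^2\big(\pi_{-l}(g_lx)-\pi_{-l}(x)\big),\qquad\Delta=D-4\partial,$$
$$Z_\delta=\{x\in K^G:\Delta(gx)\le\delta\mbox{ for all }g\in G\}.$$
The set $Z_\delta$ is closed and invariant, and it contains $Z^\circ$. Since $\partial$ has integral zero for every invariant measure,
\begin{equation} \label{E-defect}
\int D\,d\mu\le\delta\quad\mbox{for every invariant probability measure }\mu\mbox{ on }Y\times Z_\delta.
\end{equation}

The graph on $G$ with edges $\{g,g_lg\}$ is a $4$-regular forest. Orient each tree towards one of its ends, so that every vertex has three incoming edges. Define $x^*\in K^G$ by $x^*(g)_{-l}=1$ if the edge $\{g_l^{-1}g,g\}$ points away from $g$, all other entries being $0$. Then $\partial(gx^*)=3-2=1$ for every $g$. This is a Ponzi scheme in the sense of Block and Weinberger \cite{BW}. It lets us interpolate between any two points without increasing $\Delta$.

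\begin{lemma} \label{L-path}
Let $x,x'\in K^G$, $h\in G$ and $\theta\in[0,1]$. Then
$$\Delta\big((1-\theta)^2x+2\theta(1-\theta)hx^*+\theta^2x'\big)\le(1-\theta)^2\Delta(x)+\theta^2\Delta(x').$$
\end{lemma}
\begin{proof}
Write the combination as $x''=e_1x+e_2hx^*+e_3x'$. By symmetry we may assume $\theta\le1/2$, so that $e_3\le e_2$. Then $\rho(x'',x)\le2e_2$, and $D(x)\le e_1D(x)+2e_2$ because $D\le1$. Hence
$$D(x'')\le e_1D(x)+e_3D(x')+4e_2.$$
On the other hand, $\partial(x'')=e_1\partial(x)+e_2+e_3\partial(x')$.
\end{proof}

Call a map $\Pi:W\to W$ a \emph{substitution of density at most $\eta$} if there are $\ell\in\Nb$ and continuous injections $A_{\bar y}:K\to K$ for $\bar y\in Y_\ell$, all but at most $\eta|Y_\ell|$ of them the identity, such that
$$\Pi(y,x)=(y,x'),\qquad x'(g)=A_{(gy)|_\ell}(x(g)).$$
A substitution is an equivariant embedding. A composition of substitutions is a substitution, and the density bounds add.

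\begin{lemma} \label{L-plant}
For all $\delta>0$ and $0<\eta<1$ there is a substitution $\Pi$ of density at most $\eta$ such that $\Pi(Y\times Z_{\delta/2})\subseteq Y\times Z_\delta$, and every orbit in $\Pi(W)$ comes within $\eta$ of every point of $Y\times Z_\delta$.
\end{lemma}
\begin{proof}
Take a finite $\eta/2$-dense set $\{(y^l,x^l):l\in[L]\}$ in $Y\times Z_\delta$. Since $Y$ is a Cantor set, we may choose the $y^l$ in distinct orbits. Let $R$ be large, and put
$$\theta(h)=(1-\eta/8)\max\big(0,\min(1,2-2|h|/R)\big).$$
The action on $Y$ is free. So for large $\ell$ the points $(hy^l)|_\ell$, for $|h|\le2R$ and $l\in[L]$, are distinct, and their number is at most $\eta|Y_\ell|$. We also require that the fibers of $Y\to Y_\ell$ have diameter less than $\eta/2$. For $\bar y=(hy^l)|_\ell$ and $\theta=\theta(h)$ define
$$A_{\bar y}(\zeta)=(1-\theta)^2\zeta+2\theta(1-\theta)x^*(h)+\theta^2x^l(h)\qquad(\zeta\in K).$$
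Let the other $A_{\bar y}$ be the identity. This defines a substitution $\Pi$.

Let $\Pi(y,x)=(y,x')$. Suppose that $y|_\ell=(hy^l)|_\ell$ with $|h|\le3R/2$. For $|g|\le R/2$ we have $(gy)|_\ell=(ghy^l)|_\ell$ and $|\theta(gh)-\theta(h)|\le2|g|/R$. So, with $\theta=\theta(h)$,
\begin{equation} \label{E-near}
\rho\big(x',(1-\theta)^2x+2\theta(1-\theta)hx^*+\theta^2hx^l\big)\to0\quad\mbox{as }R\to\infty,
\end{equation}
uniformly in $x,y,h,l$. If there is no such pair $(h,l)$, then $x'(g)=x(g)$ for all $|g|\le R/2$, and \eqref{E-near} holds with $\theta=0$.

Let $x\in Z_{\delta/2}$. By Lemma~\ref{L-path}, the value of $\Delta$ at the combination in \eqref{E-near} is at most
$$(1-\theta)^2\delta/2+\theta^2\delta\le\delta-(\eta/8)^2\delta/2.$$
Since $\Delta$ is uniformly continuous, $\Delta(x')\le\delta$ once $R$ is large. By equivariance $\Pi(Y\times Z_{\delta/2})\subseteq Y\times Z_\delta$.

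Finally, for each $l$, every orbit in $W$ contains a point $(y,x)$ with $y|_\ell=y^l|_\ell$. There $\theta=1-\eta/8$, so the combination in \eqref{E-near} is within $\eta/4$ of $x^l$. For large $R$, the point $\Pi(y,x)$ is thus within $\eta/2$ of $(y^l,x^l)$.
\end{proof}

We now choose numbers $\delta_n>0$ and substitutions $\Pi_n$ inductively. Write $\Pi^{(n)}=\Pi_1\circ\dots\circ\Pi_{n-1}$, with $\Pi^{(1)}$ the identity, and
$$X_n=\Pi^{(n)}(Y\times Z_{\delta_n}).$$
Fix finite open covers $\cU_n$ of $W$ of mesh less than $1/n$. Given $\Pi^{(n)}$, apply Proposition~\ref{P-width} to the preimage of $\cU_n$ under $\Pi^{(n)}$. By \eqref{E-defect} we obtain $\delta_n>0$, with $\delta_n\le\delta_{n-1}/2$ if $n>1$, such that
\begin{equation} \label{E-stage}
\cD_\Sigma(\cU_n|_{X_n})\le1/n\quad\mbox{for every }\Sigma.
\end{equation}
Then take $\Pi_n$ from Lemma~\ref{L-plant} for $\delta_n$ and a number $\eta_n\le2^{-n-1}$, so small that $\Pi^{(n)}$ sends points within $\eta_n$ of each other to points within $1/n$ of each other.

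The sets $X_n$ are nonempty, closed, invariant and decreasing. Every orbit in $X_{n+1}$ is $1/n$-dense in $X_n$. Hence
$$X=\bigcap_{n\ge1}X_n$$
is minimal. It projects onto $Y$, so the action on $X$ is free. Note that each $\Pi^{(n)}$ has density at most $1/2$.

\begin{proof}[Proof of Theorem~\ref{T-main}(1)]
A finite open cover $\cU$ of $X$ is refined by $\cU_n|_X$ for all large $n$. By \eqref{E-stage}, $\cD_\Sigma(\cU)\le\cD_\Sigma(\cU_n|_{X_n})\le1/n$ for all such $n$.
\end{proof}

\section{Sofic Metric Mean Dimension} \label{S-metric}

In this section we prove parts (2) and (3) of Theorem~\ref{T-main}. Like the comparison of the two mean dimensions in \cite[Theorem 4.2]{LW} and \cite[Theorem 6.1]{Li}, the argument uses Lipschitz maps to a cube. Here, however, the cube is covered only when the action $\sigma^s$ is allowed to vary.

\begin{proposition} \label{P-metric}
For every compatible metric $\rho'$ on $X$ and every $m\in\Nb$ one has $\mdim_{\Sigma_0,\rM}(X,\rho')\ge m/4$.
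\end{proposition}
\begin{proof}
For $i\in[m]$ choose a $\rho'$-Lipschitz function $f_i:X\to[0,1]$ which is $0$ on $X\cap\{\pi_i=0\}$ and $1$ on $X\cap\{\pi_i=1\}$. Let $L\ge1$ be a common Lipschitz constant. By Tietze's theorem we may extend $f_i$ to a continuous function $W\to[0,1]$ which is $0$ on $\{\pi_i=0\}$ and $1$ on $\{\pi_i=1\}$.

Fix $0<\varepsilon<1/(4L)$, a nonempty finite $F\subseteq G$ and $\delta>0$, and put $T=\lfloor1/(4L\varepsilon)\rfloor$. We shall take $N$ large, and then $k$ large depending on $N$. In particular $k\ge\ell$, where $Y_\ell$ is the level on which the substitution $\Pi^{(N)}$ is defined.

For $v\in V_k$ choose $y(v)\in Y$ such that $y(v)|_k$ is the $Y_k$-coordinate of $v$. Let $V'$ be the set of $v\in V_k$ for which the map $A_{y(v)|_\ell}$ of $\Pi^{(N)}$ is the identity. Then $|V'|\ge|V_k|/2$. We extend each $z\in[0,1]^{V'\times[m]}$ by zero to $V_k\times[m]$. In the notation of Lemmas~\ref{L-continuous} and \ref{L-models}, define
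$$\Phi(z,s)(v,i)=\sum_{\sigma\in\cS_k}w_\sigma(s)\,f_i\Big(\Pi^{(N)}\big(y(v),(\xi_{z,s})^{\sigma,v}\big)\Big)\qquad(v\in V',\ i\in[m]).$$
The map $\Phi$ is continuous. At each of the points where $f_i$ is evaluated here, $\pi_i$ takes the value $z(v,i)$. So $\Phi(z,s)(v,i)=z(v,i)$ whenever $z(v,i)\in\{0,1\}$.

Let $\zeta\in\{1/T,2/T,\dots,1\}^{V'\times[m]}$. On the cube $[0,1]^{V'\times[m]}\times[0,1]^{P_k}$, each coordinate of the map
$$(z,s)\mapsto\big(\Phi(z,s)-\zeta,\ s-\Psi(z,s)\big)$$
is non-positive on the corresponding lower face and non-negative on the upper face. By the Poincar\'e-Miranda theorem the map has a zero $(z,s)$. Put
$$\tilde\varphi(v)=\Pi^{(N)}\big(y(v),(\xi_{z,s})^{\sigma^s,v}\big),$$
and let $\varphi_\zeta(v)$ be a point of $X$ nearest to $\tilde\varphi(v)$ in the metric $\rho$.

For fixed $N$ and $k\to\infty$, the following hold for all but $o(|V_k|)$ points $v$, uniformly in $\zeta$.
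\begin{itemize}
\item The point $\tilde\varphi(v)$ is within $o(1)$ of $X_N$. This follows from Lemma~\ref{L-models}, since $\Psi(z,s)=s$ and $Z^\circ\subseteq Z_{\delta_N}$.
\item For $g\in F$ one has $\rho(\tilde\varphi(\sigma^s_g(v)),g\tilde\varphi(v))=o(1)$. Indeed $y(\sigma^s_g(v))$ and $gy(v)$ have the same image in $Y_k$.
\item If $v\in V'$ and $i\in[m]$, then $|f_i(\tilde\varphi(v))-\zeta(v,i)|=o(1)$. This follows from $\Phi(z,s)=\zeta$, Lemma~\ref{L-continuous} and the uniform continuity of $f_i\circ\Pi^{(N)}$.
\end{itemize}
Now $X_N\to X$ in the Hausdorff metric, and $\rho$ and $\rho'$ are uniformly equivalent on $X$. So we can fix $N$ such that, for all large $k$ and all $\zeta$,
$$\varphi_\zeta\in\Map(\rho',F,\delta,\sigma^s),$$
and there is a set $E_\zeta\subseteq V'$ with $|E_\zeta|\le|V_k|/4$ such that
\begin{equation} \label{E-hit}
|f_i(\varphi_\zeta(v))-\zeta(v,i)|<\frac1{4T}\quad\mbox{for all }v\in V'\setminus E_\zeta\mbox{ and }i\in[m].
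\end{equation}

For each $\sigma\in\cS_k$ fix a $(\rho'_\infty,\varepsilon)$-separated subset of $\Map(\rho',F,\delta,\sigma)$ of largest size, and let $n_k$ be the maximum of these sizes. To each $\zeta$ assign the triple $(\sigma^s,\psi,E_\zeta)$, where $\psi$ belongs to the set fixed for $\sigma^s$ and $\rho'_\infty(\psi,\varphi_\zeta)<\varepsilon$. By \eqref{E-hit} and $L\varepsilon\le1/(4T)$, we have $|f_i(\psi(v))-\zeta(v,i)|<1/(2T)$ for $v\in V'\setminus E_\zeta$. So the triple determines $\zeta$ outside $E_\zeta\times[m]$. Consequently
$$T^{m|V_k|/2}\le T^{m|V'|}\le|\cS_k|\cdot n_k\cdot2^{|V_k|}\cdot T^{m|V_k|/4}.$$
Every member of $\cS_k$ is a term of $\Sigma_0$, and $F$ and $\delta$ were arbitrary. Using \eqref{E-few} we conclude that
$$h^\varepsilon_{\Sigma_0,\infty}(\rho')\ge\frac m4\log\Big\lfloor\frac1{4L\varepsilon}\Big\rfloor-\log2.$$
Divide by $|\log\varepsilon|$ and let $\varepsilon\to0$.
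\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}(2) and (3)]
By Proposition~\ref{P-metric}, $\mdim_{\Sigma_0,\rM}(X,\rho')=+\infty$ for every $\rho'$. In particular, for all $F$ and $\delta$ the $\Map$ spaces of $X$ are nonempty for infinitely many terms of $\Sigma_0$. Thus $\mdim_{\Sigma_0}(X)\ge0$, and (1) gives equality. If $X$ embedded into $([0,1]^m)^G$, then $\mdim_{\Sigma_0,\rM}(X)\le m$ by \cite[Proposition 4.6 and Theorem 7.1]{Li}, which is impossible.
\end{proof}

\section{Dynamical Dimension and Small Boundaries} \label{S-Ddim}

In this section $G$ is an arbitrary countable sofic group, acting on a compact metrizable space $X$. The \emph{dynamical dimension} \cite{Mey} is
$$\Ddim(X)=\sup_\cU\inf_{\cV}\sup_\mu\int_X\Big(\sum_{V\in\cV}1_V-1\Big)d\mu.$$
Here $\cU$ ranges over finite open covers, $\cV$ over finite open covers refining $\cU$, and $\mu$ over invariant Borel probability measures. The action has the \emph{small-boundary property} if $X$ has a base of open sets whose boundaries are null for all such $\mu$. This implies $\Ddim(X)\le0$ \cite[Theorem 5.1]{Mey}.

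\begin{theorem} \label{T-Ddim}
For every sofic approximation sequence $\Sigma$ of $G$ there is a compatible metric $\rho'$ on $X$ with $\mdim_{\Sigma,\rM}(X,\rho')\le\Ddim(X)$.
\end{theorem}

For $G=\Zb$ this is due to Gutman, Pessil and Wang \cite{GPW}, and the weaker inequality $\mdim_\Sigma\le\Ddim$ was announced in \cite{Mey}. We use the same Baire category scheme as \cite{Lin, GPW}.

\begin{proof}
If there is no invariant measure, both sides are $-\infty$ \cite[Remark 2.6]{Li}. So assume $0\le\Ddim(X)<\infty$, and fix a compatible metric $\rho_0$. For $f\in C(X,\ell^2)$ put $\rho^f(x,x')=\|f(x)-f(x')\|$ and
$$H_\varepsilon(f)=\inf_{F,\delta}\varlimsup_{i\to\infty}\frac1{d_i}\log N_\varepsilon\big(\Map(\rho_0,F,\delta,\sigma_i),\rho^f_\infty\big).$$
When $f$ is injective, $\rho^f$ is a compatible metric and $H_\varepsilon(f)=h^\varepsilon_{\Sigma,\infty}(\rho^f)$. Let $\beta_k=\Ddim(X)+1/k$, and let $O_k$ be the interior of the set of $f$ such that $H_\varepsilon(f)\le\beta_k|\log\varepsilon|$ for some $\varepsilon<1/k$. The injective maps form a dense $G_\delta$ subset of $C(X,\ell^2)$, so it suffices to show that each $O_k$ is dense.

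Given $f$, choose a finite open cover $\cV$ of small mesh whose mean order is less than $\beta_{k+1}$ for every invariant measure. Take a partition of unity $(p_V)$ with ${\rm supp}\,p_V\subseteq V$, and points $x_V\in V$. Then $f'=\sum_Vp_Vf(x_V)$ is as close to $f$ as we wish. The function $r(x)=|\{V:x\in{\rm supp}\,p_V\}|-1$ is upper semicontinuous. By Lemma~\ref{L-empirical} there are $F$ and $\delta$ such that $\sum_vr(\varphi(v))<\beta_{k+1}d$ for all $\sigma:G\to\Sym(d)$ and $\varphi\in\Map(\rho_0,F,\delta,\sigma)$.

The point $f'(x)$ lies in the convex hull of $r(x)+1$ of the points $f(x_V)$. There are at most $2^{|\cV|}$ such hulls. For $\varepsilon<1$, a hull of $r+1$ of these points is covered by at most $(c/\varepsilon)^r$ sets of diameter less than $\varepsilon$, where $c\ge1$ does not depend on $\varepsilon$. Hence
$$H_\varepsilon(f')\le|\cV|\log2+\beta_{k+1}\log(c/\varepsilon)\le\beta_k|\log3\varepsilon|$$
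for all small $\varepsilon$. Since $H_{3\varepsilon}(f'')\le H_\varepsilon(f')$ whenever $\|f''-f'\|<\varepsilon$, we get $f'\in O_k$.
\end{proof}

The following consequence answers \cite[Question 8.6]{Li}.

\begin{corollary} \label{C-SBP}
If the action has the small-boundary property, then $\mdim_{\Sigma,\rM}(X)$ is $0$ or $-\infty$ for every $\Sigma$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{T-main}(4)]
Combine part (2) with Theorem~\ref{T-Ddim} and Corollary~\ref{C-SBP}.
\end{proof}

If $G$ is infinite and amenable and the action has the uniform Rokhlin property, then $\Ddim(X)=\mdim(X)$ \cite[Theorem 9.2]{Mey}. In that case Theorem~\ref{T-Ddim} and \cite[Theorems 3.1 and 6.1]{Li} give (L1). By contrast, Theorem~\ref{T-main} shows that for free minimal actions of free groups the finiteness of $\Ddim$ cannot be read off from the numbers $\mdim_\Sigma$, even taken all together.

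In the proof of Proposition~\ref{P-metric}, the terms of $\Sigma_0$ which carry the entropy depend on the metric. So the following remains open.

\begin{question}
Let $G$ be a non-abelian free group of finite rank, and let $\Sigma$ come from a decreasing chain of finite-index normal subgroups with trivial intersection. Does $\mdim_\Sigma(X)=\mdim_{\Sigma,\rM}(X)$ hold for every free minimal action of $G$?
\end{question}

\end{document}
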